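\documentclass[a4paper,twoside,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\pt}{\mathfrak{t}}
\newcommand{\Norm}{\mathfrak{N}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\hs}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\title{On the $32$-rank of class groups of $\QQ(\sqrt{-2p})$ for $p\equiv 3\bmod 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

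\begin{document}
\maketitle

\begin{abstract}
We prove that the primes $p\equiv 3\bmod 4$ for which the class group of $\QQ(\sqrt{-2p})$ has an element of order $32$ have natural density $\frac1{32}$, as predicted by the Cohen--Lenstra heuristics. This appears to be the first density theorem for the $32$-rank in a family of quadratic fields parametrized by one prime. We give a criterion for $32$ to divide the class number, in terms of a quartic residue symbol attached to a prime above $p$ in $\QQ(\sqrt{1+\sqrt2})$, and we show unconditionally that this symbol oscillates with a power saving.
\end{abstract}

\section{Introduction}
Let $p$ be an odd prime and let $h(-2p)$ be the class number of $\QQ(\sqrt{-2p})$. The $2$-part of the class group is cyclic, so its structure is known once we know which powers of $2$ divide $h(-2p)$. For $k\geq1$ and $X\geq 3$, put
$$
\delta(X;2^k)=\frac{|\{p\leq X:\ p\equiv 3\bmod 4,\ 2^k\mid h(-2p)\}|}{|\{p\leq X\}|}.
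$$
The Cohen--Lenstra heuristics suggest that $\delta(X;2^k)\to 2^{-k}$ for every $k$; this is \cite[Conjecture 1]{Mil1}. For $p\equiv3\bmod 4$ it is classical that $h(-2p)$ is even, that it is divisible by $4$ exactly when $p\equiv7\bmod 8$, and that it is divisible by $8$ exactly when $p\equiv15\bmod16$. This settles $k\leq3$. Milovic \cite[Theorem 1]{Mil1} proved the case $k=4$.

The picture is similar in the other families $\{\QQ(\sqrt{dp})\}_p$. Stevenhagen \cite{Ste1} showed that the $8$-rank is always determined by the Frobenius class of $p$ in a fixed number field. Densities for the $16$-rank have been found for $\QQ(\sqrt{-2p})$ with $p\equiv1\bmod4$ \cite{KM1}, for $\QQ(\sqrt{-p})$ \cite{KM2,Koy}, for $\QQ(\sqrt{-3p})$ with $p\equiv1\bmod 4$ \cite{Pic}, and for $\QQ(\sqrt{2p})$ \cite{Mil2}. The last paper also shows that each of the equations $x^2-2py^2=-1,\pm2$ is solvable for a set of primes with lower and upper densities in $[\frac{21}{64},\frac{11}{32}]$, where Stevenhagen \cite{Ste2} conjectures $\frac13$. The remaining gap is a question about the $32$-rank and beyond. The methods of Smith \cite{Smith} and of Koymans and Pagano \cite{KP} reach all $2^k$-ranks, but they need discriminants with many prime factors. We know of no earlier density theorem for the $32$-rank in a family parametrized by one prime. Our main result is the following.

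\begin{theorem}\label{T1}
We have
$$\lim_{X\to\infty}\delta(X;32)=\frac1{32}.$$
\end{theorem}

In view of the case $k=4$, this is a consequence of the next estimate.

\begin{theorem}\label{T2}
With $\delta=10^{-7}$, we have
$$
\sum_{\substack{p\leq X,\ p\equiv3\bmod4\\ 16\mid h(-2p)}}(-1)^{h(-2p)/16}\ll X^{1-\delta}.
$$
\end{theorem}

The results on the $16$-rank rest on explicit divisibility criteria, such as those of Leonard and Williams \cite{LW}. We prove a criterion of the same kind for divisibility by $32$. For $r,s\in\ZZ$ and $z\in\ZZ[i]$, set
\begin{equation}\label{UVW}
U=r^2+2s^2-\re\big((1-i)z^2\big),\qquad V=|z|^2-2rs,\qquad W=\bar z^2-(1-i)r^2.
\end{equation}

\begin{theorem}\label{T3}
Let $p\equiv15\bmod16$ be prime. There exist $r,s,z$ with $U^2-2V^2=-2p$ and $V\equiv1\bmod8$. For any such triple with $\gcd(r,V)=1$, we have
$$
(-i)^{(V-1)/8}\leg VW_{\QQ(i)}\leg V{|r|}=
\begin{cases}
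1&\text{if }h(-2p)\equiv0\bmod32,\\
-1&\text{if }h(-2p)\equiv16\bmod32,\\
\pm i&\text{if }h(-2p)\equiv8\bmod16.
\end{cases}
$$
Here the first symbol is the quartic residue symbol in $\ZZ[i]$ and the second is the Jacobi symbol.
\end{theorem}

Proposition~\ref{crit} gives a version without the coprimality condition. For $p=127$ we may take $(r,s,z)=(-1,0,8+3i)$. Then $V=73$, $W=54-47i$, the quartic symbol is $-i$, and the product is $-1$. For $p=223$ we may take $(1,2,6+3i)$. Then $V=41$, $W=26-35i$, the quartic symbol is $i$, and the product is $1$. Indeed $h(-254)=16$ and $h(-446)=32$.

We do not obtain the cases $k\geq6$. Nor do we improve the bounds on Stevenhagen's conjecture, which concern primes $p\equiv1\bmod8$; see Section~\ref{comment}.

\section{Main strategy}\label{strategy}
Let $p\equiv15\bmod16$. A representation $U^2-2V^2=-2p$ yields a character of order $4$ of the class group and an ideal class of order $4$. Evaluating one on the other gives the $16$-rank \cite{Mil1}. For the $32$-rank we need a class of order $8$. To get one, we must multiply $U-V\sqrt2$ by a square $\eta^2$ so that the new value of $V$ is a perfect square. This amounts to solving a conic that depends on $p$, and we have no formula for a solution.

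We get around this by writing $U-V\sqrt2$ as the norm of an element $\alpha$ of
$$K=\QQ(\theta),\qquad \theta=\sqrt{1+\sqrt2}.$$
We define a quartic symbol $[\alpha]$, modeled on the Jacobi--Kubota symbol of Friedlander and Iwaniec \cite{FI}. The character value that we want is essentially $[\alpha\eta]$. On the other hand, $[\alpha\eta]/[\alpha]$ is a purely $2$-adic quantity, and so the unknown $\eta$ drops out. This is done in Section~\ref{algebra}.

In Section~\ref{sequence} we use $[\alpha]$ to construct numbers $a_\nn$, indexed by the non-zero ideals of $K$, such that $|a_\nn|\leq1$ and
\begin{equation}\label{agree}
\sum_{\substack{p\leq X\\p\equiv15\bmod16}}\cos\frac{\pi h(-2p)}{16}=2\re\sum_{\Norm\pp\leq X}a_\pp+O(X^{1/2}).
\end{equation}
Here $\Norm$ is the absolute norm and $\pp$ runs over prime ideals. The left side is the sum in Theorem~\ref{T2}. We will prove two estimates.

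\begin{prop}\label{PI}
With $\delta_1=1/180000$, we have, uniformly in the ideal $\dd$,
$$\sum_{\Norm\nn\leq X,\ \dd\mid\nn}a_\nn\ll X^{1-\delta_1}.$$
\end{prop}

\begin{prop}\label{PII}
With $\delta_2=1/24$, we have, for every $\epsilon>0$ and uniformly for $|v_\mm|,|w_\nn|\leq1$,
$$\sum_{\Norm\mm\leq M}\sum_{\Norm\nn\leq N}v_\mm w_\nn a_{\mm\nn}\ll_\epsilon(M+N)^{\delta_2}(MN)^{1-\delta_2+\epsilon}.$$
\end{prop}

By the form of Vinogradov's method in \cite[Proposition 5.2]{FIMR}, any bounded sequence satisfying two such estimates, with $0<\delta_1,\delta_2<1$, also satisfies
$$\sum_{\Norm\pp\leq X}a_\pp\ll_\epsilon X^{1-\delta_1\delta_2/(2+\delta_2)+\epsilon}.$$
As $\delta_1/49>10^{-7}$, Theorems~\ref{T2} and \ref{T1} follow.

Proposition~\ref{PII} is proved by a standard argument. For Proposition~\ref{PI}, the method of \cite{FIMR} fixes three coordinates of $\alpha$ and leads to character sums of length $X^{1/4}$ and modulus about $X$, just outside the range of Burgess's inequality. We instead sum along lines in many directions, and keep only those lines on which the modulus has three prime factors of a convenient size. On these lines the $q$-analogue of van der Corput's method, due to Heath-Brown \cite{HB} and to Graham and Ringrose \cite{GR}, gives a power saving. We then show that these lines cover the range of summation almost evenly.

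\section{Algebraic criteria}\label{algebra}
\subsection{Preliminaries}
Let $F$ be a number field containing $i$. For $a,b\in\OO_F[1/2]$ with $b\neq0$, let $(a/b)_F$ be the product of the quartic residue symbols $(a/\pp)^{v_\pp(b)}$ over the odd primes $\pp\mid b$. We call $a$ and $b$ \emph{coprime} if they have no common odd prime factor; otherwise the symbol is $0$. A symbol without subscript and with rational entries is a Jacobi symbol. For $F'/F$ finite, $a\in F$ and $b\in F'$, we use the standard rules
\begin{equation}\label{normrule}
\leg ab_{F'}=\leg a{N_{F'/F}b}_F,\qquad\leg ba_{F'}=\leg{N_{F'/F}b}a_F,
\end{equation}
and their quadratic analogues. In particular, for odd $m\in\ZZ$ and odd $c\in\ZZ[i]$,
\begin{equation}\label{rat}
\leg{c^2}m_{\QQ(i)}=\leg{|c|^2}{|m|},\qquad\leg{m^2}c_{\QQ(i)}=\leg m{|c|^2}.
\end{equation}
Also $(n/m)_{\QQ(i)}=1$ for $n\in\ZZ$ coprime to $m$. By the supplement to quartic reciprocity,
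$$\psi(m):=\leg{1+i}m_{\QQ(i)}=(-i)^{(m^2-1)/8}.$$
This is an even Dirichlet character of order $4$ modulo $16$, and it corresponds to the field $\QQ(\sqrt{2+\sqrt2})$.

The polynomial $T^4-2T^2-1$ of $\theta$ has discriminant $-2^{10}$, and that of $\theta-1$ is $T^4+4T^3+4T^2-2$. Hence $\OO=\ZZ[\theta]$ is the ring of integers of $K$, and $\theta-1$ generates the only prime above $2$. The Minkowski bound is less than $4$ and there is no ideal of norm $3$, so $\OO$ is a principal ideal domain. We write $N=N_{K/\QQ}$ and note that $N(\theta)=-1$. Each $\alpha\in\OO$ is uniquely of the form
$$\alpha=r+s\sqrt2+tw'+w\theta^{-1}\quad\text{with } w'=\theta \text{ and } r,s,t,w\in\ZZ,$$
and we identify $\OO$ with $\ZZ^4$ by $\alpha\mapsto(r,s,t,w)$. Put $z=t+iw$ and define $U,V,W$ by \eqref{UVW}. Direct expansion gives
\begin{equation}\label{ident}
N_{K/\QQ(\sqrt2)}\alpha=U-V\sqrt2,\qquad|W|^2=2r^2U+V(|z|^2+2rs).
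\end{equation}

Let $L=K(i)$, and let $\tau$ be the involution of $L$ that fixes $i$ and sends $\theta$ to $i/\theta$. Then $\tau\sqrt2=-\sqrt2$ and $U+V\sqrt2=|\tau\alpha|^2$. In particular, $N(\alpha)<0$ implies $V>0$. Put
$$\varphi=\theta+i/\theta,\qquad\varphi'=\theta-i/\theta,\qquad\varpi=2/\varphi.$$
Then $\varphi^2=2+2i$, $\varphi\varphi'=2\sqrt2$ and $\varpi^2=1-i$. The fixed field of $\tau$ is $E=\QQ(i,\varpi)$, and $\varpi$ generates the only prime of $E$ above $2$. Let $R=\OO_E[1/2]$. The map
$$\alpha\mapsto v(\alpha)=(x(\alpha),y(\alpha))=\Big(\frac{\alpha+\tau\alpha}{\varphi},\ \frac{\alpha-\tau\alpha}{\varphi'}\Big)$$
is an $R$-linear isomorphism $\OO_L[1/2]\to R^2$. For $\alpha\in\OO$ we find
\begin{equation}\label{xy}
x=\bar z+r\varpi,\qquad y=z+s\varphi,\qquad N_{E/\QQ(i)}x=W,\qquad V=\bar zy-s\varphi x\equiv-r\varpi y\bmod x.
\end{equation}

Let $\OO_1$ be the set of $\alpha\in\OO$ divisible exactly once by $\theta-1$. For $\alpha\in\OO_1$ we have $U^2-2V^2\equiv2\bmod4$, so $U$ is even and $V$ is odd. It follows that $z,r,x,y,W$ are all odd. If instead $\alpha$ is odd, then exactly one of $r$ and $z$ is odd, so $x$ has valuation $0$ or $1$ at $\varpi$.

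We normalize the quartic Hilbert symbols of $E$ so that $(a,b)_\pp=(a/\pp)^{v_\pp(b)}$ when $\pp$ is odd and $a$ is a unit at $\pp$. They are bimultiplicative and skew-symmetric, they satisfy $(a,-a)_\pp=(a,1-a)_\pp=1$, and their product over all $\pp$ is $1$; see \cite[V.3 and VI.8]{Neu}. We write $\hs{a,b}$ for the symbol at $\varpi$. Thus
\begin{equation}\label{recip}
\hs{a,b}=\leg ba_E\leg ab_E^{-1}\qquad\text{for coprime non-zero }a,b\in R.
\end{equation}
Elements congruent to $1$ modulo $16$ are fourth powers in $E_\varpi$. It follows from this, \eqref{normrule} and \eqref{recip} that $\hs{m,n}=1$ for all odd $m,n\in\ZZ$.

\subsection{A quartic Jacobi--Kubota symbol}
We call $\alpha\in\OO$ \emph{primitive} if $\alpha$ and $\tau\alpha$ are coprime, or equivalently if $x$ and $y$ are coprime. When $x\ne0$ we define
$$[\alpha]=\leg yx_E.$$
This is non-zero exactly when $\alpha$ is primitive. The properties of $[\alpha]$ come from the following variant of Kubota's calculation \cite{Kub}.

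\begin{lemma}\label{pair}
Let $v=(x,y)$ and $v'=(x',y')$ lie in $R^2$, with $x,y$ coprime, and let $\Delta=xy'-x'y$. There is $\omega\in R$ with $v'\equiv\omega v\bmod\Delta$. If also $x',y'$ are coprime and $xx'\Delta\neq0$, then for any such $\omega$,
$$\leg{y'}{x'}_E=\leg yx_E\leg\omega\Delta_ES(v,v')^{-1},\qquad S(v,v')=\hs{\Delta,x'/x}\hs{x',x}\hs{-1,x}.$$
If $x$ is an odd integer of $E$ and $x'\equiv x\bmod16\OO_E$, then $S(v,v')=1$.
\end{lemma}

\begin{proof}
If $ax+by=1$ with $a,b\in R$, then $\omega=ax'+by'$ will do. Let $\pp$ be odd and let $S_\pp$ be defined like $S$, but with the Hilbert symbol at $\pp$. By the product formula, it suffices to show that
$$S_\pp=\leg{y'}\pp^{v_\pp(x')}\leg y\pp^{-v_\pp(x)}\leg\omega\pp^{-v_\pp(\Delta)},$$
where a factor with exponent $0$ is $1$. We drop the subscript $\pp$ from the Hilbert symbols.

If $\pp\nmid xx'$, then $S_\pp=(x'/x,\Delta)^{-1}$, and $x'/x\equiv\omega\bmod\pp$ when $\pp\mid\Delta$. If $\pp$ divides $x'$ but not $x$, then $\Delta\equiv xy'$ is a unit and $S_\pp=(\Delta/x,x')=(y',x')$. If $\pp$ divides $x$ but not $x'$, then $\Delta\equiv-x'y$ is a unit and $S_\pp=(-x'/\Delta,x)=(y,x)^{-1}$.

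Finally, suppose that $\pp$ divides both. Then $y,y'$ are units and $\omega\equiv y'/y\bmod\pp$. Put $c=x'y/(xy')$. Since $1-c=\Delta/(xy')$, we have
$$(\Delta,c)=(xy',c)=(x,x')(x,y)(y',x')(-1,x)^{-1}.$$
As $x'/x=cy'/y$, this gives $S_\pp=(y',x')(y,x)^{-1}(y'/y,\Delta)^{-1}$, as required.

In the last assertion $x'/x$ is a fourth power in $E_\varpi$, so $S=\hs{x,x}\hs{-1,x}=1$.
\end{proof}

The next lemma is the analogue of the multiplier rule \cite[Lemma 20.1]{FI}.

\begin{lemma}\label{mult}
Let $\alpha\in\OO_1$ and let $\beta\in\OO$ be odd. Then
$$[\alpha\beta]=\lambda(\alpha,\beta)[\alpha][\beta]\leg\alpha{\tau\beta}_L,\qquad\lambda(\alpha,\beta)=\frac{S(v(1),v(\alpha))}{S(v(\beta),v(\alpha\beta))}.$$
The factor $\lambda(\alpha,\beta)$ depends only on $\alpha$ and $\beta$ modulo $32$.
\end{lemma}

\begin{proof}
Both sides vanish unless $\alpha\beta$ is primitive, so assume that it is. Write $y=y(\alpha)$. We have $v(1)=(\varpi,0)$ and $[1]=1$, and the pair $v(1),v(\alpha)$ has determinant $\varpi y$. Multiplication by $\beta$ is $E$-linear with determinant $\beta\tau(\beta)$, so the pair $v(\beta),v(\alpha\beta)$ has determinant $\beta\tau(\beta)\varpi y$.

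Choose $\omega$ as in Lemma~\ref{pair} for the second pair. Then $\alpha\equiv\omega\bmod\tau(\beta)y$ in $\OO_L[1/2]$. Hence $\omega$ also serves for the first pair, and by \eqref{normrule},
$$\leg\omega{\beta\tau(\beta)}_E=\leg\omega{\tau\beta}_L=\leg\alpha{\tau\beta}_L.$$
Applying Lemma~\ref{pair} to both pairs and dividing gives the formula. The factor $\lambda$ is a product of symbols $\hs{\cdot,\cdot}$ in $-1$, $\varpi$, $x(\alpha)$, $y$, $x(\beta)$, $x(\alpha\beta)$ and $\beta\tau(\beta)$. Each of these has valuation at most $1$ at $\varpi$, which proves the last assertion.
\end{proof}

\subsection{The normalized symbol}
For $\alpha\in\OO_1$ put
$$\{\alpha\}=[\alpha]\leg{-\varpi}x_E\hs{x,r}.$$
By \eqref{recip}, the last two factors depend only on $\alpha$ modulo $16$.

\begin{lemma}\label{explicit}
Let $\alpha\in\OO_1$ and $\gcd(r,V)=1$. Then
$$\{\alpha\}=\leg VW_{\QQ(i)}\leg V{|r|}.$$
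If moreover $V=A^2$, with $A>0$ coprime to $U$, then $\{\alpha\}=(2U/A)$.
\end{lemma}

\begin{proof}
We have $W\equiv\bar z^2$ and $V\equiv|z|^2$ modulo $r$. So $r$ and $x$ are coprime, and \eqref{normrule} and \eqref{rat} give $(x/r)_E=(W/r)_{\QQ(i)}=(V/|r|)$. By \eqref{xy} and \eqref{recip},
$$\leg VW_{\QQ(i)}=\leg Vx_E=[\alpha]\leg{-\varpi}x_E\leg rx_E=\{\alpha\}\leg xr_E.$$
This proves the first formula. If $V=A^2$, then \eqref{rat} gives $\{\alpha\}=(A/|W|^2)$. As $|W|^2\equiv1\bmod4$, this equals $(|W|^2/A)$, which is $(2U/A)$ by \eqref{ident}.
\end{proof}

The following invariance is what will remove the solution of the conic.

\begin{lemma}\label{eta}
Let $\alpha\in\OO_1$ and $\eta=m+n\sqrt2$, where $m,n\in\ZZ$, $\gcd(m,n)=1$ and $32\mid n$. If $\alpha\eta$ is primitive, then $\{\alpha\eta\}=\psi(m)^{-1}\{\alpha\}$.
\end{lemma}

\begin{proof}
We evaluate the factors in Lemma~\ref{mult} for $\beta=\eta$. Since $v(\eta)=(m\varpi,n\varphi)$ and $(n/m)_E=1$, we have $[\eta]=(\varphi/m)_E$.

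Next, $(\alpha/\tau\eta)_L=(\rho/\tau\eta)_{\QQ(\zeta_8)}$ with $\rho=U-V\sqrt2$. We claim that this is $1$. Let $\mathfrak q$ be a prime of $\ZZ[\sqrt2]$ dividing $\tau\eta$; it does not divide $2\rho$. If $\mathfrak q$ splits in $\QQ(\zeta_8)$, the symbols of the real number $\rho$ at the two primes above it are complex conjugates, so their product is $1$. If $\mathfrak q$ is inert, then $\Norm\mathfrak q\equiv3\bmod4$, so $(\Norm\mathfrak q^2-1)/4$ is a multiple of $\Norm\mathfrak q-1$ and the symbol is $1$.

Modulo $32$ we have $x(\alpha\eta)\equiv mx$, $r(\alpha\eta)\equiv mr$ and $\eta\tau(\eta)\equiv m^2$. Therefore
$$
\lambda(\alpha,\eta)^{-1}=\frac{\hs{m^2\varpi y,x/\varpi}\hs{mx,m\varpi}\hs{-1,m\varpi}}{\hs{\varpi y,x/\varpi}\hs{x,\varpi}\hs{-1,\varpi}}
=\hs{m,x/\varpi}^2\hs{m,\varpi}\hs{x,m}=\hs{m,x/\varpi}.
$$
Since $\hs{m,\varpi}=(\varpi/m)_E$ and $(\varphi\varpi/m)_E=(2/m)_E=1$, we obtain $[\alpha\eta]=[\alpha]\hs{x,m}$. Also $\hs{mx,mr}=\hs{x,m}\hs{x,r}$. Hence
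$$\{\alpha\eta\}=\{\alpha\}\hs{x,m}^2\leg{-\varpi}m_E.$$
Now $\hs{x,m}^2$ is a quadratic Hilbert symbol. It equals the Hilbert symbol of $N_{E/\QQ}x=|W|^2$ and $m$ over $\QQ_2$, which is $1$ because $|W|^2\equiv1\bmod4$ and $m$ is odd. Finally, $(-\varpi/m)_E=((i-1)/m)_{\QQ(i)}=\psi(m)^{-1}$, because $(i-1)(1+i)$ is rational.
\end{proof}

\subsection{The formula for the $32$-rank}
Let $p\equiv15\bmod16$ be prime. We call $\alpha\in\OO$ \emph{admissible} for $p$ if $N(\alpha)=-2p$ and $V\equiv1\bmod8$.

The prime $p$ splits in $\QQ(\sqrt2)$, and exactly one of $1\pm\sqrt2$ is a square modulo $p$, since their product is $-1$. So there are exactly two primes $\pp$ of degree one above $p$ in $K$. Let $\alpha$ generate $(\theta-1)\pp$. Multiplication by $\theta$ changes the sign of $N(\alpha)$. If $N(\alpha)=-2p$, then $V^2=p+2(U/2)^2$, which forces $U\equiv2\bmod4$ and $V\equiv\pm1\bmod8$. Multiplication by $\theta^2$ then replaces $V$ by $3V-2U\equiv-V\bmod8$. In particular, admissible generators exist.

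We also note that
\begin{equation}\label{U8}
U\equiv2\bmod8\qquad\text{for admissible }\alpha.
\end{equation}
Indeed, $r$ and $t+w$ are odd, so $V\equiv1\bmod4$ shows that $s$ is even. Then $U\equiv1-t^2-2tw+w^2\bmod8$. As $U\equiv2\bmod4$, the integer $t$ is even and $w$ is odd, and $U\equiv2-t(t+2w)\equiv2\bmod8$.

\begin{prop}\label{crit}
Let $\alpha$ be admissible for $p$. Then $(-i)^{(V-1)/8}\{\alpha\}$ is $1$, $-1$ or $\pm i$ according as $h(-2p)$ is $0\bmod32$, $16\bmod32$ or $8\bmod16$. In particular, its real part is $\cos(\pi h(-2p)/16)$.
\end{prop}

\begin{proof}
For $\eta=m+n\sqrt2$, let $r',U',V'$ be the quantities attached to $\alpha\eta$. Then $U'-V'\sqrt2=(U-V\sqrt2)\eta^2$, so
$$r'=rm+2sn,\qquad U'=U(m^2+2n^2)-4Vmn,\qquad V'=f(m,n),$$
where $f(m,n)=Vm^2-2Umn+2Vn^2$ is positive definite of discriminant $-8p$.

\emph{Step 1: a point on the conic $f(m,n)=A^2$.} The conic has real points, and it has the $2$-adic point $(1,0,\sqrt V)$. For a prime $\ell\nmid2p$, the form $f$ represents $1$ over $\ZZ_\ell$. Since $U^2-2V^2=-2p$, the integer $V$ is coprime to $pU$, and
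$$\leg Vp=\leg pV=\leg{-2p}V=1.$$
So $(1,0,\sqrt V)$ is also a $p$-adic point. By the Hasse--Minkowski theorem and weak approximation, there are integers $m,n$ and $A>0$ with
$$f(m,n)=A^2,\qquad\gcd(m,n)=1,\qquad32\mid n,\qquad\gcd\big(A,2pf(2s,-r)\big)=1.$$
Note that $f(2s,-r)\neq0$, as $r$ is odd.

Let $\ell$ be a prime dividing $A$. If $\ell\mid r'$, then $(2s,-r)$ is a multiple of $(m,n)$ modulo $\ell$, so $\ell\mid f(2s,-r)$, which is false. If $\ell\mid U'$, then $\ell$ divides $(U-V\sqrt2)\eta^2$. As $\ell\nmid2p$, it then divides $\eta$, which is also false. So Lemma~\ref{explicit} gives $\{\alpha\eta\}=(2U'/A)\neq0$, and Lemma~\ref{eta} applies. Since $A^2\equiv m^2V\bmod32$, we get
\begin{equation}\label{key}
\psi(A)\leg{2U'}A=\psi(A)\psi(m)^{-1}\{\alpha\}=(-i)^{(A^2-m^2)/8}\{\alpha\}=(-i)^{(V-1)/8}\{\alpha\}.
\end{equation}

\emph{Step 2: a class of order $8$.} Let $k=\QQ(\sqrt{-2p})$ and let $\pt$ be its prime above $2$, whose class has order $2$. The element
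$$\mu=U'+(m^2-2n^2)\sqrt{-2p}$$
has norm $2A^4$, and no prime factor of $A$ divides $2p\,U'$. Hence $(\mu)=\pt\aaa^4$, where $\aaa$ has norm $A$ and is coprime to its conjugate $\bar\aaa$. The class of $\bar\aaa$ has order $8$.

\emph{Step 3: a character of order $4$.} As in \cite[Section 2]{Mil1}, we compare the unramified quartic extension of $k$ with a cyclotomic one. Let $\chi$ be the product of $\psi\circ\Norm$ and the quadratic character of $k(\sqrt\mu)/k$, viewed as a character of the absolute Galois group of $k$. It is unramified at every odd prime.

As $-p\equiv1\bmod16$, we have $k_\pt=\QQ_2(\sqrt2)$ and $\sqrt{-2p}\equiv\pm\sqrt2\bmod8$. By \eqref{U8}, $\mu\equiv2\pm\sqrt2\bmod8$. So $\mu/(2\pm\sqrt2)\equiv1\bmod4\sqrt2$, and this quotient is a square in $k_\pt$. Since $(2+\sqrt2)(2-\sqrt2)$ is also a square, both factors of $\chi$ restrict at $\pt$ to the quadratic character of $k_\pt(\sqrt{2+\sqrt2})/k_\pt$. Thus $\chi$ is unramified at $\pt$ too, and it is a character of the class group. Its square cuts out $k(\sqrt2)$, so it has order $4$.

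Since $\mu\equiv2U'\bmod\bar\aaa$ and $\OO_k/\bar\aaa\cong\ZZ/A\ZZ$, the value $\chi(\bar\aaa)$ is the left side of \eqref{key}. Let the cyclic $2$-part of the class group have order $2^e$. A class of order $8$ is the $2^{e-3}$-th power of a generator of it. So $\chi(\bar\aaa)=(\pm i)^{2^{e-3}}$, which proves the proposition.
\end{proof}

Theorem~\ref{T3} follows from Proposition~\ref{crit} and Lemma~\ref{explicit}.

\subsection{A comment on the formula}\label{comment}
Squaring the formula in Theorem~\ref{T3} and using \eqref{ident} gives
$$(-1)^{h(-2p)/8}=(-1)^{(V-1)/8}\leg{U/2}V,\qquad p=V^2-2(U/2)^2.$$
For $V\equiv1\bmod16$ this is the criterion of Leonard and Williams \cite[Theorem 3]{LW}. Our symbol is thus a square root of theirs, defined after passing from $\QQ(\sqrt2)$ to $K$.

We used the fact that the class of order $4$ and the character of order $4$ both come from the factorization of $p$ in $\QQ(\sqrt2)$. For $\QQ(\sqrt{-p})$, and for $\QQ(\sqrt{-2p})$ with $p\equiv1\bmod8$, they come from two different quadratic fields. We have no analogue of Lemma~\ref{eta} in those cases.

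\section{Construction of the spin sequence}\label{sequence}
Let $u\equiv1\bmod32$ be a unit of $\OO$ and let $\alpha\in\OO_1$. Then $\lambda(\alpha,u)=\lambda(\alpha,1)=1$, so Lemma~\ref{mult} gives $[\alpha u]=[\alpha][u]$. Hence $[\alpha u^4]=[\alpha]$. Let $\UU$ be the group of these fourth powers $u^4$. It has finite index in $\OO^\times$, and its elements have norm $1$.

If $N(\alpha)\equiv2\bmod32$ and $V\equiv1\bmod8$, put
$$c(\alpha)=(-i)^{(V-1)/8}\leg{-\varpi}x_E\hs{x,r},$$
and put $c(\alpha)=0$ otherwise. This function is supported on $\OO_1$ and depends only on $\alpha$ modulo $32$. Define
\begin{equation}\label{defa}
a_\nn=\frac1{[\OO^\times:\UU]}\sum_\alpha c(\alpha)[\alpha],
\end{equation}
where $\alpha$ runs over the generators of $(\theta-1)\nn$ of negative norm, modulo $\UU$, and terms with $c(\alpha)=0$ are omitted. Then $|a_\nn|\leq1$, and $a_\nn=0$ unless $\nn$ is odd.

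Let $\pp$ have prime norm $p$. If $p\not\equiv15\bmod16$, then $a_\pp=0$. Otherwise the discussion before Proposition~\ref{crit} shows that exactly a quarter of the generators of $(\theta-1)\pp$ modulo $\UU$ are admissible. So $\re a_\pp=\frac14\cos(\pi h(-2p)/16)$. There are two such $\pp$ above $p$, and there are $O(X^{1/2})$ prime ideals of higher degree with norm at most $X$. This proves \eqref{agree}.

\section{Proof of Proposition~\ref{PI}}
\subsection{Reduction to boxes}
A \emph{box} is a product of four intervals. We will prove the following.

\begin{prop}\label{box}
Let $H\geq2$, let $B\subset[-H,H]^4$ be a box, let $Q$ be a positive multiple of $32$, and let $\alpha_0\in\OO_1$. Then, with an absolute implied constant,
$$\sum_{\alpha\in B,\ \alpha\equiv\alpha_0\bmod Q}[\alpha]\ll H^{4-1/5000}.$$
\end{prop}

To deduce Proposition~\ref{PI}, take the usual fundamental cone for the action of $\UU$ on $K\otimes\RR$. The sum in question becomes a constant times the sum of $c(\alpha)[\alpha]$ over $\alpha\in(\theta-1)\dd$ in $X^{1/4}\mathcal R$, where $\mathcal R$ is a fixed bounded region with Lipschitz boundary. This set lies in $[-H,H]^4$ for some $H\asymp X^{1/4}$.

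Put $\kappa=1/45000$. If $\Norm\dd>H^\kappa$, the trivial bound $O(X/\Norm\dd)$ is $O(H^{4-\kappa})$. Otherwise, split the sum into residue classes modulo $32\Norm\dd$ and cubes of side $H^{1-\kappa}$. The cubes meeting the boundary contribute $O(H^{4-\kappa})$. The rest gives $O(H^{8\kappa})$ sums as in Proposition~\ref{box}, with total $O(H^{4-\kappa})$. As $\kappa/4=\delta_1$, Proposition~\ref{PI} follows.

\subsection{Lines and weights}
We now prove Proposition~\ref{box}. We may assume that $H$ is large. Put
$$G=\lfloor H^{1/2000}\rfloor,\qquad P=H^{3/4},\qquad\Gamma=\{1,\ldots,G\}^4\subset\OO.$$
We may assume that $Q\leq G$, as otherwise the trivial bound suffices. Let $f(\alpha)=[\alpha]$ for $\alpha\in B$ with $\alpha\equiv\alpha_0\bmod Q$, and let $f(\alpha)=0$ otherwise.

For $\gamma\in\Gamma$, consider the linear map
$$\Delta_\gamma:\OO\to\OO_E,\qquad\Delta_\gamma(\alpha)=x(\alpha)y(\gamma)-y(\alpha)x(\gamma).$$
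It vanishes exactly when $\alpha/\gamma\in K\cap E=\QQ$, so it has rank $3$. It is constant on each \emph{line} $\alpha+\ZZ\gamma$. Its values on $B$ have conjugates of size $O(HG)$. Note that $\Delta_\gamma(\sqrt2)=-\varphi x(\gamma)\neq0$.

Let $\PP$ be the set of ideals $\pp_1\pp_2\pp_3$ of $\OO_E$ such that the $\Norm\pp_j$ are distinct rational primes in $(P,2P]$. By the prime ideal theorem,
$$\sigma:=\sum_{\dd\in\PP}\frac1{\Norm\dd}\asymp(\log H)^{-3}.$$
Let $\nu_\gamma(\alpha)$ be the number of $\dd\in\PP$ dividing $\Delta_\gamma(\alpha)$ if $\Delta_\gamma(\alpha)\neq0$, and let it be $0$ otherwise. This weight is constant on lines, and it is $O(1)$ for $\alpha$ of size $O(H)$.

\subsection{Cancellation along lines}
\begin{lemma}\label{lines}
For every $\gamma\in\Gamma$ we have $\sum_\alpha f(\alpha)\nu_\gamma(\alpha)\ll H^{4-1/500}G^3$.
\end{lemma}

\begin{proof}
Write $\Delta=\Delta_\gamma(\alpha)$ and $D=N_{E/\QQ}\Delta\ll(HG)^4$. Only $\Delta\neq0$ matters.

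We first discard the $\alpha\in B$ for which the squarefull part of $D$ exceeds $Z=H^{1/100}$, in the manner of \cite[Section 3]{KM3}. For these, $\Delta$ lies in an ideal $\ee$ of squarefull norm with $Z<\Norm\ee\ll(HG)^4$. Distinct elements of $\ee$ are at distance $\gg\Norm\ee^{1/4}$, and the values of $\Delta_\gamma$ lie in a three-dimensional space. So $O(H^3G^3\Norm\ee^{-3/4})$ values lie in $\ee$, and each is taken by $O(H)$ points of $B$. The sum of $\Norm\ee^{-3/4}$ over these ideals is $O(Z^{-1/5})$. Thus we discard $O(H^{4-1/500}G^3)$ points.

There are $O(H^3G)$ lines meeting $B$. On each, the points congruent to $\alpha_0$ modulo $Q$ form at most $Q$ progressions $\alpha+\ZZ Q\gamma$. It therefore suffices to show that
\begin{equation}\label{goal}
\Sigma:=\sum_{n\in I}[\alpha+nQ\gamma]\ll H^{1-1/80}
\end{equation}
for each such progression on a remaining line with $\nu_\gamma\neq0$, and each interval $I$ of length $O(H)$. We may assume that $\alpha$ is primitive, since $\Sigma=0$ if the progression has no primitive element.

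\emph{Step 1: the summand is a character.} Choose $\xi\in R$ with $v(\gamma)\equiv\xi v(\alpha)\bmod\Delta$. For $n\neq0$ the pair $v(\alpha),v(\alpha+nQ\gamma)$ has determinant $nQ\Delta$, and we may take $\omega=1+nQ\xi$ in Lemma~\ref{pair}. As $\omega\equiv1\bmod nQ$ and $32\mid Q$, we get
\begin{equation}\label{char}
[\alpha+nQ\gamma]=[\alpha]\leg{1+nQ\xi}\Delta_E
\end{equation}
when $\alpha+nQ\gamma$ is primitive. Otherwise some odd prime divides both coordinates of $v(\alpha+nQ\gamma)$. This prime does not divide $nQ$, so it divides $\Delta$ and $\omega$. Thus \eqref{char} holds for all $n$.

The last symbol in \eqref{char} is a product of functions $F_\ell(n)$ over the odd primes $\ell\mid D$, where $F_\ell$ has period $\ell$ and $|F_\ell|\leq1$. Call a prime $\ell\mid D$ \emph{regular} if $\ell^2\nmid D$ and $\ell\nmid2QN_{E/\QQ}x(\gamma)$. For regular $\ell$, one prime of $E$ above $\ell$ divides $\Delta$. It has degree one, it divides $\Delta$ once, and it does not divide $Q\xi$. So $F_\ell(n)$ is a constant times $\chi_\ell(n+b_\ell)$, where $b_\ell\in\ZZ$ and $\chi_\ell$ is a Dirichlet character of order $4$ modulo $\ell$. The primes that are not regular have product $O(ZG^5)$.

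Since $\nu_\gamma\ne0$, there are three regular primes in $(P,2P]$. The other regular primes have product $O(H^{7/4}G^4)$. Let $q$ be the largest of these four numbers; the other three are at most $2P$. Attaching the non-regular primes to one of those three, we can write the summand in \eqref{goal} as
$$\chi(n+b)\Phi_1(n)\Phi_2(n)\Phi_3(n),\qquad\chi=\prod_{\ell\mid q}\chi_\ell.$$
Here $q$ is squarefree, $H^{3/4}\leq q\ll H^{7/4}G^4$, and each $\Phi_j$ is bounded by $1$ and has a period $q_j\leq H^{4/5}$ coprime to $q$.

\emph{Step 2: differencing.} Let $Y=\lfloor H^{1/10}\rfloor$. Suppose that $|\Psi|\leq1$ and that $\Psi$ is supported on an interval of length $O(H)$. Averaging over the shifts $n\mapsto n+hq_j$ with $1\leq h\leq Y$ and applying Cauchy's inequality gives
$$\Big|\frac1H\sum_n\Phi_j(n)\Psi(n)\Big|^2\ll\frac1Y+\frac1Y\sum_{h=1}^Y\Big|\frac1H\sum_n\Psi(n+hq_j)\overline{\Psi(n)}\Big|.$$
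The same holds with $\Phi_j$ replaced by any function bounded by $1$ with period $q_j$. Three applications yield
$$\Big|\frac\Sigma H\Big|^8\ll\frac1Y+\frac1{Y^3}\sum_{h_1,h_2,h_3=1}^Y\Big|\frac1H\sum_{n\in I_h}\ \prod_{e\in\{0,1\}^3}\chi^{(-1)^{e_1+e_2+e_3}}\Big(n+b+\sum_je_jh_jq_j\Big)\Big|,$$
where $I_h$ is an interval of length $O(H)$ and $\chi^{-1}$ means $\bar\chi$.

Let $\ell\mid q$ and $\ell\nmid h_1h_2h_3$. The element $\prod_j(1-T^{h_jq_j})$ of $\mathbb F_2[T]/(T^\ell-1)$ is non-zero, as we see by evaluating it at a primitive $\ell$-th root of unity. Hence the rational function of $n$ inside $\chi_\ell$ has a zero or pole of odd order modulo $\ell$. By Weil's bound, the complete sum modulo $\ell$, twisted by any additive character, is $O(\sqrt\ell)$. Completing the sum and using the Chinese remainder theorem \cite[Chapters 11 and 12]{IK}, we find that the sum over $n\in I_h$ is
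$$\ll(H/q+1)\,q^{1/2+\epsilon}\gcd(q,h_1h_2h_3)^{1/2}.$$
The last factor is $O(q^\epsilon)$ on average over the $h_j$. Therefore
$$|\Sigma/H|^8\ll H^{-1/10}+H^{\epsilon}\big(H^{-3/8}+H^{-1/8}G^2\big)\ll H^{-1/10},$$
which is \eqref{goal}.
\end{proof}

\subsection{Distribution of the weights}
\begin{lemma}\label{level}
Let $\gamma\in\Gamma$, let $B'\subset[-H,H]^4$ be a box, let $1\leq q\leq P$, and let $\beta\in\OO$. Then
$$\sum_{\alpha\in B',\ \alpha\equiv\beta\bmod q}(\nu_\gamma(\alpha)-\sigma)\ll H^{15/4}G.$$
\end{lemma}

\begin{proof}
For $\dd\in\PP$, let $\Lambda_\dd=\{\alpha\in\OO:\dd\mid\Delta_\gamma(\alpha)\}$. No prime factor of $\dd$ divides $\Delta_\gamma(\sqrt2)$, whose norm is $O(G^4)$. So $\Lambda_\dd$ has index $\Norm\dd\asymp H^{9/4}$. Its successive minima satisfy $\lambda_1\geq1$ and hence, by Minkowski's second theorem, $\lambda_2\ll H^{3/4}$.

As $q$ is coprime to $\Norm\dd$, the points of $\Lambda_\dd$ congruent to $\beta$ form a coset of $q\Lambda_\dd$. By the standard lattice point estimate \cite[Theorem 5.4]{Wid}, the number of them in $B'$ is
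$$\frac{\operatorname{vol}B'}{q^4\Norm\dd}+O\Big(1+\frac H{\lambda_1}+\frac{H^2}{\lambda_1\lambda_2}+\frac{H^3}{\lambda_1\lambda_2\lambda_3}\Big)=\frac{\operatorname{vol}B'}{q^4\Norm\dd}+O\Big(\frac{H^3}{\lambda_2^2}\Big).$$
If $\lambda_2\leq J$, where $1\le J\ll H^{3/4}$, then $\Lambda_\dd$ contains a vector of length at most $J$ outside $\QQ\gamma$. Such vectors lie on $O(J^3G)$ lines, and each of these lines lies in $O(1)$ of the lattices $\Lambda_\dd$. So $O(J^3G)$ ideals $\dd$ have $\lambda_2\leq J$. Summing dyadically over $J$, the errors total $O(H^{15/4}G)$.

The points with $\Delta_\gamma(\alpha)=0$ have been counted $O(H|\PP|)=O(H^{13/4})$ times in all. Finally, the number of $\alpha\in B'$ congruent to $\beta$ is $q^{-4}\operatorname{vol}B'+O(H^3)$. The lemma follows.
\end{proof}

We write $\mathbb E_\gamma$ for the average over $\gamma\in\Gamma$.

\begin{lemma}\label{variance}
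We have $\sum_{\alpha\in B}|\mathbb E_\gamma\nu_\gamma(\alpha)-\sigma|^2\ll H^4/G$.
\end{lemma}

\begin{proof}
Let $u_\gamma=(\nu_\gamma-\sigma)1_B$, a bounded function on $\ZZ^4$. By Parseval's identity we must bound the integral of $|\mathbb E_\gamma\widehat u_\gamma(\xi)|^2$ over $\xi\in(\RR/\ZZ)^4$. Put $T=\lfloor H/G^2\rfloor$ and let $\|\cdot\|$ denote the distance to the nearest integer. Let $\mathfrak M$ be the set of $\xi$ such that $\|\xi\cdot\gamma\|\leq G/T$ for four linearly independent $\gamma\in\Gamma$.

For $1\leq n\leq T$ we have $u_\gamma(\alpha+n\gamma)=u_\gamma(\alpha)$ for all but $O(H^3TG)=O(H^4/G)$ points $\alpha$. So $u_\gamma$ differs from
$$u_\gamma^*(\alpha)=\frac1T\sum_{n=1}^Tu_\gamma(\alpha+n\gamma)$$
by a function whose squared $\ell^2$-norm is $O(H^4/G)$. Moreover,
$$|\widehat{u_\gamma^*}(\xi)|\leq|\widehat u_\gamma(\xi)|\min\Big(1,\frac1{T\|\xi\cdot\gamma\|}\Big).$$
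If $\xi\notin\mathfrak M$, the $\gamma\in\Gamma$ with $\|\xi\cdot\gamma\|\leq G/T$ lie in a hyperplane, so there are at most $G^3$ of them. Cauchy's inequality then gives
$$|\mathbb E_\gamma\widehat{u_\gamma^*}(\xi)|^2\ll G^{-1}\,\mathbb E_\gamma|\widehat u_\gamma(\xi)|^2.$$
Hence the complement of $\mathfrak M$ contributes $O(H^4/G)$.

If $\xi\in\mathfrak M$, Cramer's rule gives $\xi=a/q+O(G^4/T)$ with $a\in\ZZ^4$ and $1\leq q\ll G^4$. So $\mathfrak M$ has measure $O(G^{44}H^{-4})$. Splitting into classes modulo $q$, summing by parts in each variable, and applying Lemma~\ref{level}, we get
$$\widehat u_\gamma(\xi)\ll q^4(1+HG^4/T)^4H^{15/4}G\ll G^{41}H^{15/4}.$$
Thus $\mathfrak M$ contributes $O(G^{126}H^{7/2})$, which is also $O(H^4/G)$.
\end{proof}

We can now remove the weights. By Lemma~\ref{lines}, Cauchy's inequality and Lemma~\ref{variance},
$$\sigma\sum_\alpha f(\alpha)=\mathbb E_\gamma\sum_\alpha f(\alpha)\nu_\gamma(\alpha)-\sum_\alpha f(\alpha)\big(\mathbb E_\gamma\nu_\gamma(\alpha)-\sigma\big)\ll H^{4-1/500}G^3+H^4G^{-1/2}.$$
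The right side is $O(H^{4-1/4000})$ and $\sigma\gg(\log H)^{-3}$. This proves Proposition~\ref{box}.

\section{Proof of Proposition~\ref{PII}}
We follow the treatment of bilinear forms in \cite{FI,FIMR}. For each odd ideal $\nn$, fix a generator $\beta_\nn$ with coordinates $O(\Norm\nn^{1/4})$. In the definition \eqref{defa} of $a_{\mm\nn}$, the generators are $(\theta-1)u\beta_\mm\beta_\nn$, with $u$ in a fixed set of representatives for $\OO^\times/\UU$. Fix $u$, the classes of $\beta_\mm$ and $\beta_\nn$ modulo $32$, and the signs of their norms. Apply Lemma~\ref{mult} with $\alpha=(\theta-1)u\beta_\mm$ and $\beta=\beta_\nn$, and absorb into the coefficients all factors that depend on only one variable. It then suffices to bound
$$\mathcal B=\sum_a\sum_bv_aw_b\chi_b(a),\qquad\chi_b(a)=\leg a{\tau b}_L.$$
Here $|v_a|,|w_b|\leq1$, and $a$ and $b$ run over the chosen generators of norm at most $M$ and $N$ in absolute value, in fixed classes modulo $32$. By quartic reciprocity in $L$, the symbol $\chi_b(a)$ is a fixed multiple of $(\tau b/a)_L$, and this equals $\chi_a(b)$ because $\tau$ fixes $i$. So we may assume that $N\leq M$.

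The function $\chi_b\overline{\chi_{b'}}$ on $\OO$ is periodic modulo $q=|N_{K/\QQ}(bb')|$. We claim that it has mean zero unless $q$ is squarefull. Suppose that a prime $\ell$ divides $q$ exactly once. Then $bb'$ has exactly one prime factor $\mathfrak l$ above $\ell$; it has degree one and occurs once. The component of $\chi_b\overline{\chi_{b'}}$ at $\ell$ is the quartic symbol modulo $\tau(\mathfrak l\OO_L)$, or its conjugate. Modulo this ideal, $\tau\theta=i/\theta$ is congruent to a rational integer, so $i$ is congruent to an element of $\OO$. Since $\OO_L[1/2]=\OO[1/2][i]$, the map $\OO\to\OO_L/\tau(\mathfrak l\OO_L)$ is surjective. The quartic symbol is a non-trivial character of the units of this quotient, as $\ell$ is unramified in $L$. The claim follows from the Chinese remainder theorem.

By H\"older's inequality and the multiplicativity of $\chi_b$,
$$|\mathcal B|^{12}\ll N^{11}\sum_b\Big|\sum_av_a\chi_b(a)\Big|^{12}=N^{11}\sum_{c\in C}v'_c\sum_bw'_b\chi_b(c),$$
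where $C\subset\OO$ is a cube of side $\asymp M^3$, $|w'_b|\leq1$, and $v'_c\ll M^\epsilon$ by the divisor bound. Cauchy's inequality gives
$$|\mathcal B|^{24}\ll N^{22}M^{12+\epsilon}\sum_{b,b'}\Big|\sum_{c\in C}\chi_b(c)\overline{\chi_{b'}(c)}\Big|.$$
There are $O(N^{1+\epsilon})$ pairs $b,b'$ with $q$ squarefull, and for these the inner sum is $O(M^{12})$. For the other pairs, dividing $C$ into cubes of side $q\le N^2$ shows that the inner sum is $O(N^2M^9)$. As $N\leq M$, we conclude that
$$|\mathcal B|^{24}\ll N^{22}M^{12+\epsilon}\big(N^{1+\epsilon}M^{12}+N^4M^9\big)\ll M^{24+2\epsilon}N^{23}.$$
Thus $\mathcal B\ll(MN)^{1+\epsilon}N^{-1/24}$, which proves Proposition~\ref{PII}.

\end{document}
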